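\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\TT}{\mathbb T}
\newcommand{\IE}{\mathbb E}
\newcommand{\IP}{\mathbb P}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\eps}{\varepsilon}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\one}{\mathbf 1}

\begin{document}
\title{The exact threshold for pathwise uniqueness of nonnegative solutions to heat equations with jumps and colored noise}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study nonnegative solutions of $\partial_tX=LX+X^\gamma\dot W$ on the torus of any dimension. The operator $L$ generates a symmetric L\'evy motion of index $\beta\in(0,2]$. The noise is white in time, and in space it is white or has a correlation kernel with singularity $|x-y|^{-\alpha}$. We prove that, as soon as the motion has jumps, pathwise uniqueness holds if and only if $\gamma\ge\frac12+\frac{\alpha}{2\beta}$. The counterexamples use neither a change of sign nor a drift. For the Laplacian the same criterion holds in the presence of any nonnegative source that is not identically zero. In particular, the exponent of Rippl and Sturm cannot be lowered by passing to nonnegative solutions, and the density equation of the super-stable process can fail to have a strong solution.
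\end{abstract}

\section{Introduction}

The subject of this paper is the equation
\begin{equation}\label{spde}
\frac{\partial X}{\partial t}=LX+\sigma(X)\dot W+b(x),\qquad X(0,\cdot)=X_0,
\end{equation}
on the torus $\TT=\RR^q/\ZZ^q$, $q\ge1$. Here $L$ is the generator of a L\'evy process, $\dot W$ is a Gaussian noise, and $X_0,b\ge0$ are continuous. The case of most interest is $\sigma(X)=X^\gamma$ and $b=0$.

Equations of this form describe population densities. For $q=1$, white noise and $\gamma=\frac12$, the solution is the density of the superprocess with motion $L$, see \cite{KS88,Per02}. Colored noise arises from branching in a random environment \cite{Stu03} and allows function-valued solutions in every dimension. In these models only nonnegative solutions have a meaning.

For the Laplacian on $\RR^q$ and a $\gamma$-H\"older coefficient, pathwise uniqueness was proved by Mytnik and Perkins \cite{MP11} for white noise and $\gamma>\frac34$. Li, Xiong and Yang \cite{LXY26} added the case $\gamma=\frac34$. For a noise with correlation singularity $|x-y|^{-\alpha}$, Rippl and Sturm \cite{RS13} improved on \cite{MPS06} and obtained the condition $\gamma>\frac12+\frac\alpha4$, which they expected to be sharp.

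Mueller, Mytnik and Perkins \cite{MMP14} showed that $\frac34$ is sharp for white noise, but their solutions change sign. The counterexamples among nonnegative solutions that we know of all concern the Laplacian with white noise and $\gamma\le\frac12$. Burdzy, Mueller and Perkins \cite{BMP10} treated $\gamma<\frac12$ and Chen \cite{Che15} treated $\gamma=\frac12$, both with a source $b\not\equiv0$. Li and Sun \cite{LS26} recently removed the source for $\gamma=\frac12$. This leaves the question of where the threshold for nonnegative solutions lies. We answer it for every motion with jumps, and for every nonzero source.

We now state our assumptions. Let $L$ generate a symmetric L\'evy process in $\RR^q$ with L\'evy measure $\nu$, and let it act on periodic functions. Write $Le^{i\xi\cdot x}=-\Psi(\xi)e^{i\xi\cdot x}$. We assume that for some $\beta\in(0,2]$
\begin{equation}\label{symbol}
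c|\xi|^\beta\le\Psi(\xi)\le C|\xi|^\beta\qquad\text{for all large }|\xi|.
\end{equation}
Examples are $-(-\Delta)^{\beta/2}$ and, with $\beta=2$, Brownian motion plus an arbitrary symmetric jump part. We denote the semigroup by $P_t$ and its kernel on $\TT$ by $p_t$.

The noise is a Gaussian martingale measure \cite{Wal86,Dal99} with $\la W(\phi),W(\psi)\ra_t=t\,k(\phi,\psi)$, where $k(\phi,\psi)=\iint\phi(x)\psi(y)k(x,y)\,dx\,dy$. With $|x-y|$ the distance on $\TT$, we assume
\begin{equation}\label{kernel}
c|x-y|^{-\alpha}\le k(x,y)\le C|x-y|^{-\alpha},\qquad 0<\alpha<\beta\wedge q.
\end{equation}
We also allow white noise if $q=1<\beta$. In that case $\alpha=1$ and $k(x,y)=\delta(x-y)$.

A \emph{solution} is an adapted random field, continuous on $\RR_+\times\TT$, that satisfies \eqref{spde} when tested against smooth functions, or equivalently in mild form. \emph{Pathwise uniqueness} means that any two solutions on the same filtered space, with the same $W$ and $X_0$, agree almost surely. We write $\la\cdot,\cdot\ra$ for the scalar product in $L^2(\TT)$. The coefficient $\sigma:\RR\to\RR_+$ is continuous, vanishes on $(-\infty,0]$ and grows at most linearly. The following fact is standard and is also a by-product of Section~\ref{sec2}.

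\begin{theorem}\label{exist}
Equation \eqref{spde} has a nonnegative solution on some filtered probability space.
\end{theorem}

Our main result is stated in terms of
\[
\gamma_c=\frac12+\frac{\alpha}{2\beta}\in\Big(\frac12,1\Big).
\]

\begin{theorem}\label{main}
\begin{enumerate}
\item[(a)] If $\sigma$ is locally H\"older continuous of order $\gamma_c$, then pathwise uniqueness holds.
\item[(b)] Let $0<\gamma<\gamma_c$. Suppose that for some $y_1>0$
\begin{equation}\label{sigma}
\sigma(y)\le Cy^\gamma\ \text{ for }y\ge0,\qquad \sigma(y)\ge cy^\gamma\ \text{ for }0\le y\le y_1 .
\end{equation}
Suppose also that $X_0$ vanishes near a point $x_0$ with
\begin{equation}\label{inflow}
b(x_0)+\int X_0(x_0+y)\,\nu(dy)>0 .
\end{equation}
Then there are two nonnegative solutions, driven by the same noise, that differ with positive probability.
\end{enumerate}
\end{theorem}

Condition \eqref{inflow} says that some mass enters the empty region. Its size does not matter. For the fractional Laplacian with $\beta<2$ it holds for every $X_0\not\equiv0$ that vanishes on an open set. Whenever $\nu(\RR^q\setminus\ZZ^q)>0$ or $b\not\equiv0$, it holds for some $X_0$. This gives the announced criterion.

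\begin{corollary}\label{cor}
Let $\sigma(X)=X^\gamma$ with $0<\gamma\le1$. Assume that the motion on $\TT$ has jumps or that $b\not\equiv0$. Then pathwise uniqueness among nonnegative solutions holds for all initial conditions if and only if $\gamma\ge\gamma_c$.
\end{corollary}

For $\beta=2$ we have $\gamma_c=\frac12+\frac\alpha4$. So the exponent of \cite{RS13} is the true threshold for nonnegative solutions in every dimension, once Brownian motion is perturbed by jumps at an arbitrarily small rate.

The main contribution is part (b). Approximating a source by small impulses and following the clusters they create is an idea of \cite{BMP10,Che15}. Perturbations that disappear in the limit are also used in \cite{LS26}. Those works follow the interaction of two approximate solutions in detail. We avoid this by using a large number $N$ of approximations. If they had a common limit, that limit would dominate the clusters of all $N$ of them, although it receives only as much mass as one. A second moment estimate for clusters that evolve alone then gives a contradiction. No duality or uniqueness in law is needed.

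Part (a) makes the threshold exact and provides the comparison principle used in (b). Its proof rests on a regularization of $\int u^+$ of Moreau--Yosida type, a device familiar from porous medium equations \cite{BDR16}.

For superprocesses the result settles the existence of strong solutions, that is, of solutions adapted to the completed filtration of the noise.

\begin{theorem}\label{strong}
Let $q=1<\beta$, let the noise be white, and let $\sigma(X)=\sqrt X$ and $b=0$. If $X_0$ is as in Theorem~\ref{main}(b), then \eqref{spde} has no nonnegative strong solution.
\end{theorem}

\begin{proof}
We use the argument of Cherny \cite{Che02}. A nonnegative solution solves the martingale problem of a superprocess, which has a unique solution in law \cite[Theorem II.5.1]{Per02}. Given a solution $(X,W)$ and an independent white noise $W'$, put $\bar W=\one_{\{X=0\}}W+\one_{\{X>0\}}W'$. This is a white noise orthogonal to the martingale measure $M=\sqrt X\,W$, and $M$ is a function of $X$.

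Every square integrable function of $\bar W$ is a constant plus a stochastic integral against $\bar W$. Hence $M$ remains a martingale measure conditionally on $\bar W$. By uniqueness in law, $X$ is independent of $\bar W$. Since $W=\one_{\{X>0\}}X^{-1/2}M+\one_{\{X=0\}}\bar W$, the joint law of $(X,W)$ is the same for all nonnegative solutions. If one of them were a function of $W$, all would be the same function of $W$. This contradicts Theorem~\ref{main}(b).
\end{proof}

We close the introduction with two limitations.
\begin{enumerate}
\item For $L=\frac12\Delta$ and $b=0$, condition \eqref{inflow} fails. We do not determine the threshold for nonnegative solutions in that case.
\item We work on the torus, whereas the papers above work on $\RR^q$. Finite volume is used in Section~\ref{sec6} and in the appendix.
\end{enumerate}

\section{Proof of Theorem \ref{main}}\label{sec2}

We reduce the theorem to two propositions. The first is a comparison principle, proved in Section~\ref{sec6}.

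\begin{proposition}\label{comp}
Let $L$ satisfy \eqref{symbol}. Let $u$ be an adapted continuous field on $[s_0,s_1]\times\TT$ with $u_{s_0}\le0$ and
\begin{equation}\label{lin}
\partial_tu=Lu+g+D\dot W,
\end{equation}
where $g$ and $D$ are predictable. Suppose that there are stopping times $\tau_K$, almost surely equal to $s_1$ for large $K$, such that on $[s_0,\tau_K)$
\[
|u|,|g|\le K,\qquad g\le K|u|,\qquad |D|\le K|u|^{\gamma_c}.
\]
Then $u\le0$ almost surely.
\end{proposition}

Applied to the two differences of two solutions, with $g=0$, this proves Theorem~\ref{main}(a). From now until the end of Section~\ref{sec5} we assume the hypotheses of part (b).

Choose $r_0\in(0,\frac18)$ so that $X_0=0$ on the ball $B(x_0,2r_0)$, and set
\[
Jf(x)=\int_{|y|>r_0}f(x+y)\,\nu(dy),\qquad \bar\nu=J1,\qquad L_0=L-J+\bar\nu .
\]
The operator $L_0$ generates the motion without its long jumps, and it satisfies \eqref{symbol}. Define $\theta>0$ by $3\theta=b(x_0)+JX_0(x_0)$. Put
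\[
\kappa=\frac{\beta-\alpha}{2(1-\gamma)},\qquad a_0=\frac{\kappa+q}{\beta}.
\]
The assumption $\gamma<\gamma_c$ is equivalent to $\kappa<\beta$, and so to $a_0<1+q/\beta$. For $\eps\in(0,\frac12)$ let
\[
\eta=\frac{5\eps}{1-\alpha/\beta},\qquad a=a_0(1+\eta)+\eps,\qquad a'=a\,\frac{1+\eps}{1-\eps}.
\]
We fix $\eps$ so small that
\begin{equation}\label{exps}
\eps<\kappa/\beta,\qquad a<2a_0,\qquad a'-a<1,\qquad a'<1+q(1-\eps)/\beta .
\end{equation}

Let $T>0$ be small. Let $B$ be the closed cube of side $T^{1/\beta}$ centered at $x_0$, and let $B'=B(x_0,R)$ with $R=2T^{(1-\eps)/\beta}$. Put
\[
V=T^{1+q/\beta},\qquad N=\lceil T^{a'}/(\theta V)\rceil .
\]
For a large integer $n$ consider the grid
\[
\cZ=\{(jn^{-\beta},x):\ 1\le j\le Tn^\beta,\ x\in B\cap n^{-1}\ZZ^q\}.
\]
For $i=1,\dots,N$ let $\cZ_i$ consist of the points with $j\equiv i\pmod N$. Define a mass $m$ and a length $\ell$ by
\[
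m=N\theta n^{-\beta-q}=\ell^{\kappa+q}.
\]
Since $\kappa<\beta$, we have $n\ell\to0$ as $n\to\infty$.

Fix a continuous probability density $\varphi$ supported in the unit ball. For $z=(s,x)\in\cZ$, the bump $\varphi_z=\ell^\kappa\varphi((\cdot-x)/\ell)$ has mass $m$. Choose Lipschitz functions $0\le\sigma_m\le\sigma$ that converge to $\sigma$ locally uniformly as $m\to0$ and satisfy $\sigma_m\ge\sigma/2$ on $[m^2,y_1]$. Inf-convolutions of $\sigma$ will do. The \emph{cluster} $w^z$ is the solution of
\begin{equation}\label{cluster}
\partial_tw=(L_0-\bar\nu)w+\sigma_m(w)\dot W\quad(t\ge s),\qquad w_s=\varphi_z .
\end{equation}
All clusters use the same noise. They are nonnegative by Proposition~\ref{comp}.

\medskip\noindent\textbf{Convention.} Constants $c,C$ may depend on the data of \eqref{spde} and on $\eps$, but not on $T$, $N$ or $n$. Statements hold for all small $T$ and all $n$ that are large depending on $T$.

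\begin{proposition}\label{success}
We have
\[
\IP\Big(\max_{z=(s,x)\in\cZ}\ \sup_{s\le t\le2T}\la w^z_t,\one_{B'}\ra\ge T^a/16\Big)\ge cT^{a'-a}.
\]
\end{proposition}

Here is a heuristic explanation. A bump of radius $r$ and height $r^\kappa$ is changed appreciably, by the noise and by the motion, in time $r^\beta$. Its mass is $r^{\kappa+q}$, so a cluster of mass $m$ grows to this size with probability about $m/r^{\kappa+q}$. Two clusters at parabolic distance $r$ are nearly independent until they reach size $r$. Their pair correlation is therefore at most of order $r^{-\kappa-q}$. A parabolic ball has volume $r^{\beta+q}$, so this correlation is integrable exactly when $\kappa<\beta$. In that case a rich enough grid contains a successful cluster with a probability that is not small. A single solution, however, receives only mass $r^{\beta+q}\ll r^{\kappa+q}$ in such a ball.

Proposition~\ref{success} is verified in Section~\ref{sec3}. We now deduce the theorem from it, using the standard estimates of Section~\ref{sec4}.

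\begin{proof}[Proof of Theorem \ref{main}(b)]
\emph{Step 1: $N$ approximate solutions.} Let $\underline X\ge0$ solve the equation in \eqref{cluster} from time $0$ with initial value $X_0$, and put
\[
\tau=T\wedge\inf\{t:\min_B(b+J\underline X_t)\le\theta\}.
\]
By continuity, $b+Je^{t(L_0-\bar\nu)}X_0\ge2\theta$ on $[0,T]\times B$. Lemma~\ref{conv}(b) therefore gives
\begin{equation}\label{tau}
\IP(\tau<T)\le CT .
\end{equation}
For $i=1,\dots,N$ let $X^i$ start from $X_0$ and solve the Lipschitz equation
\[
\partial_tX^i=LX^i+\sigma_m(X^i)\dot W+b-\theta\one_B\one_{\{t<\tau\}}+\sum_{z=(s,x)\in\cZ_i}\one_{\{s\le\tau\}}\,\delta_s(t)\,\varphi_z .
\]
Thus a part $\theta$ of the inflow into $B$ is withheld and is delivered in bumps along $\cZ_i$.

Between grid times, $\underline X-X^i$ solves \eqref{lin} with
\[
g=-J\underline X-b+\theta\one_B\one_{\{t<\tau\}}\le0,
\]
and at grid times it jumps downwards. Proposition~\ref{comp} gives $X^i\ge\underline X\ge0$.

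Now let $z=(s,x)\in\cZ_i$. On $\{s\le\tau\}$ we have $X^i_s\ge\varphi_z$. The difference $u=w^z-X^i$ solves \eqref{lin} with $L_0$ in place of $L$ and
\[
g=-\bar\nu u-JX^i-b+\theta\one_B\one_{\{t<\tau\}}\le\bar\nu|u|.
\]
Hence $X^i\ge w^z$ from time $s$ on. Define
\[
\Lambda(X)=\sup_{t\le2T}\la X_t,\one_{B'}\ra .
\]
Proposition~\ref{success} and \eqref{tau} yield
\begin{equation}\label{lower}
\IP\Big(\max_{i\le N}\Lambda(X^i)\ge T^a/16\Big)\ge cT^{a'-a}-CT .
\end{equation}

\emph{Step 2: the limit $n\to\infty$.} Keep $T$, and hence $N$, fixed. In the mild form of $X^i$, the last two terms of its equation contribute $P_{t-t\wedge\tau}F^i_{t\wedge\tau}$, where
\[
F^i_t=\sum_{z\in\cZ_i,\,s\le t}P_{t-s}\varphi_z-\theta\int_0^tP_{t-s}\one_B\,ds,\qquad t\le T,
\]
is deterministic. We claim that $F^i\to0$ uniformly.

The bumps belonging to one grid time have disjoint supports. Together they contribute at most $C\ell^\kappa$, and by Lemma~\ref{heat}(c) at most $CN\theta n^{-\beta}$ once their age exceeds $n^{-\beta}$. The times $s\in(t-\delta,t]$ therefore contribute at most $C\delta+o(1)$ to $|F^i_t|$. The earlier times contribute the error of a Riemann sum for the kernel $p$, which is uniformly continuous on $[\delta,T]\times\TT$. This proves the claim.

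By Lemma~\ref{conv}(b), the stochastic convolutions in the $X^i$ are tight in $C(\RR_+\times\TT)$ and have bounded moments. Along a subsequence, $(X^1,\dots,X^N,W)$ converges in law, locally uniformly in the first $N$ components, to a limit $(\bar X^1,\dots,\bar X^N,\bar W)$. The $\bar X^i$ are continuous and nonnegative.

The martingale property and the brackets pass to the limit, in the filtration generated by all components. So $\bar W$ is a noise with covariance $k$. Moreover,
\[
M^i_t(\phi)=\la\bar X^i_t-X_0,\phi\ra-\int_0^t\big(\la\bar X^i_s,L\phi\ra+\la b,\phi\ra\big)ds
\]
is a martingale whose bracket has density $k(\sigma(\bar X^i)\phi,\sigma(\bar X^i)\phi)$. Its bracket with $\bar W(\psi)$ has density $k(\sigma(\bar X^i)\phi,\psi)$. Consequently $M^i(\phi)-\int\sigma(\bar X^i)\phi\,d\bar W$ has zero quadratic variation, and every $\bar X^i$ solves \eqref{spde} with the noise $\bar W$. The same argument without bumps and without the term $\theta\one_B$ proves Theorem~\ref{exist}.

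The event in \eqref{lower} is closed, so \eqref{lower} also holds for the $\bar X^i$.

\emph{Step 3: an upper bound for a single solution.} Let $X$ be any nonnegative solution. Take a rescaled smooth bump $\phi$ with $\one_{B'}\le\phi\le\one_{B(x_0,2R)}$. By Lemma~\ref{heat}(b), on $B'$ we have
\[
P_t\phi\ge1-CTR^{-\beta}\ge\tfrac12\qquad\text{for }t\le2T.
\]
The function $X_0$ lies below a smooth function that vanishes on $B(x_0,r_0)$, so $P_tX_0\le Ct$ on that ball. The process
\[
\la X_t,P_{2T-t}\phi\ra+\int_t^{2T}\la b,P_{2T-s}\phi\ra\,ds,\qquad t\le2T,
\]
is thus a nonnegative local martingale with initial value at most $CTR^q$. It dominates $\frac12\la X_t,\one_{B'}\ra$. The maximal inequality gives
\begin{equation}\label{upper}
\IP\big(\Lambda(X)\ge T^a/16\big)\le CT^{1+q(1-\eps)/\beta-a}.
\end{equation}

By \eqref{exps}, for small $T$ the right side of \eqref{upper} is smaller than the right side of \eqref{lower}. Hence $\bar X^1,\dots,\bar X^N$ cannot all agree almost surely.
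\end{proof}

\section{Verification of Proposition \ref{success}}\label{sec3}

For $z=(s,x)$ and $z'=(s',x')$ put $d(z,z')=|s-s'|+|x-x'|^\beta$. The following estimates for one and two clusters are proved in Section~\ref{sec5}.

\begin{proposition}\label{events}
There are events $E_z$, $z=(s,x)\in\cZ$, with these properties.
\begin{enumerate}
\item[(a)] On $E_z$, at some time $t\in[s,s+T]$, the cluster $w^z_t$ has mass at least $T^a/16$ in $B(x,T^{(1-\eps)/\beta})$.
\item[(b)] $\frac12mT^{-a}\le\IP(E_z)\le mT^{-a}$.
\item[(c)] $\IP(E_z\cap E_{z'})\le Cm^2T^{-a}d(z,z')^{-a'}$ for $z\ne z'$.
\end{enumerate}
\end{proposition}

\begin{proof}[Proof of Proposition \ref{success}]
Let $\mathcal N=\sum_{z\in\cZ}\one_{E_z}$. The balls in (a) lie in $B'$, so it suffices to bound $\IP(\mathcal N>0)$ from below.

Distinct grid points satisfy $n^{-\beta}\le d(z,z')\le CT$. For $t\ge n^{-\beta}$, at most $C(tn^\beta)^{1+q/\beta}$ grid points have $d(z,z')\le t$. Since $a'<1+q/\beta$, summing over dyadic shells gives
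\[
m\sum_{z'\ne z}d(z,z')^{-a'}\le Cmn^{\beta+q}T^{1+q/\beta-a'}=CN\theta VT^{-a'} .
\]
Hence
\[
\IE\mathcal N\ge\tfrac12m|\cZ|T^{-a},\qquad
\IE\mathcal N^2\le m|\cZ|T^{-a}\big(1+CN\theta VT^{-a'}\big).
\]
We have $m|\cZ|\to N\theta V$ as $n\to\infty$, and $N\theta V\ge T^{a'}$ by the choice of $N$. Therefore
\[
\IP(\mathcal N>0)\ge\frac{(\IE\mathcal N)^2}{\IE\mathcal N^2}\ge\frac{cN\theta VT^{-a}}{1+CN\theta VT^{-a'}}\ge cT^{a'-a}.\qedhere
\]
\end{proof}

\section{Heat kernel estimates}\label{sec4}

The two lemmas of this section apply to both $L$ and $L_0$, and they remain valid when the kernel is multiplied by $e^{-\bar\nu t}$. Their proofs are in the appendix.

\begin{lemma}\label{heat}
\begin{enumerate}
\item[(a)] For $t>0$ the kernel $p_t$ is smooth, and
\[
\|p_t\|_\infty\le C(1+t^{-q/\beta}),\qquad \sup_{x,x'}\int p_t(x-y)k(x',y)\,dy\le C(1+t^{-\alpha/\beta}).
\]
\item[(b)] If $\phi_0\in C_c^\infty(B(0,2))$ and $r\le\frac18$, then $\|L[\phi_0(\cdot/r)]\|_\infty\le C(\phi_0)r^{-\beta}$.
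\item[(c)] For large $n$ and $t\ge n^{-\beta}$ we have $\sup_y\sum_{x\in n^{-1}\ZZ^q/\ZZ^q}p_t(y-x)\le Cn^q$.
\end{enumerate}
\end{lemma}

\begin{lemma}\label{conv}
Let $I_t(x)=\int_s^t\int p_{t-r}(x-y)D(r,y)\,W(dr\,dy)$ with $D$ predictable.
\begin{enumerate}
\item[(a)] For $p\ge2$ and $t-s\le1$,
\[
\|I_t\|_{L^p(\Omega\times\TT)}\le C_p(t-s)^{(1-\alpha/\beta)/2}\sup_{s\le r\le t}\|D_r\|_{L^p(\Omega\times\TT)} .
\]
\item[(b)] Let $s=0$ and $|D|\le K(1+|I|)$. Then on each bounded time interval some H\"older norm of $I$ has moments of all orders, with bounds that depend on $D$ only through $K$. In particular,
\[
\IP\Big(\sup_{t\le T}\|I_t\|_\infty\ge\delta\Big)\le C(K,\delta)T\qquad\text{for }\delta>0,\ T\le1 .
\]
\end{enumerate}
\end{lemma}

We also record two immediate consequences of \eqref{kernel} for bounded $f,g\ge0$:
\begin{align}
k(f,f)&\ge cr^{-\alpha}\la f,1\ra^2&&\text{if $f$ is supported in a ball of radius $r$},\label{klow}\\
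k(f,g)&\le C\varrho^{-\alpha}\la f,1\ra\la g,1\ra&&\text{if the supports are at distance at least $\varrho$}.\label{kup}
\end{align}
For white noise, \eqref{klow} is the Cauchy--Schwarz inequality and the left side of \eqref{kup} is zero.

\section{Local bounds on the clusters}\label{sec5}

In this section we prove Proposition~\ref{events}. Fix $z=(s,x)$ and write $w=w^z$. We shift time so that the cluster is born at $t_0=\ell^\beta$, and we call the shifted time its \emph{clock}. We follow the cluster for clock values $t\in[t_0,T]$, inside a ball of radius
\[
r(t)=t^{(1-\eps)/\beta}.
\]

\begin{lemma}\label{cutoff}
There is a $C^{1,2}$ function $\chi_t(y)\in[0,1]$ on $[t_0,T]\times\TT$ such that $\chi_t$ vanishes outside $B(x,r(t))$, $\chi_{t_0}\ge\frac18$ on $B(x,\ell)$, and $(\partial_t+L_0)\chi\ge0$.
\end{lemma}

\begin{proof}
Let $G$ be smooth and nondecreasing, with $G=0$ on $[0,\frac12]$ and $G=1$ on $[1,\infty)$. Put
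\[
g_t(y)=G\big(|y-x|/r(t)\big)+C_1\int_t^Tr(t')^{-\beta}\,dt' .
\]
The first term decreases in $t$. By Lemma~\ref{heat}(b), $(\partial_t+L_0)g\le0$ if $C_1$ is large. The second term is at most $C_1T^\eps/\eps\le\frac12$, and $\ell\le r(t_0)/2$. By convexity, $\chi=(1-g)_+^3$ satisfies
\[
(\partial_t+L_0)\chi\ge-3(1-g)_+^2(\partial_t+L_0)g\ge0 .\qedhere
\]
\end{proof}

Define
\[
A_t=\la w_t,\chi_t\ra,\qquad S_t=\la\sigma_m(w_t),\chi_t\ra,\qquad M_t=\int_{t_0}^t\!\int\sigma_m(w)\chi\,dW .
\]
Then $A-M$ is absolutely continuous with derivative at least $-\bar\nu A$. Until $A$ hits zero, let $Y$ be the stochastic exponential given by
\[
dY=Y\,dM/A,\qquad Y_{t_0}=m .
\]
By It\^o's formula, $A/Y$ is absolutely continuous with derivative at least $-\bar\nu A/Y$. Since $A_{t_0}\ge m/8$ and $T$ is small,
\begin{equation}\label{AY}
A_t\ge Y_t/16 .
\end{equation}
Note that $t_0^a=m^{a/a_0}<m<T^a$. Set
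\[
\zeta=\inf\{t\ge t_0:\ Y_t\le t^a\text{ or }Y_t\ge T^a\}\le T,\qquad E_z=\{Y_\zeta=T^a\}.
\]
By \eqref{AY}, $A$ stays away from zero up to $\zeta$, so these objects are well defined. From now on $Y$ is stopped at $\zeta$. It is a bounded martingale. Part (a) of Proposition~\ref{events} follows from \eqref{AY}, and the upper bound in (b) follows from $\IE Y_\zeta=m$.

For the lower bound in (b) we must show that a small cluster cannot linger. We first show that little of its mass lies where the density is high. Fix $p\ge2\vee\gamma^{-1}$.

\begin{lemma}\label{height}
Let $\ell\le\rho\le1$, $\mu=\rho^{\kappa+q}$, $H=\rho^\kappa$ and $\tau_\mu=\inf\{t:\la w_t,1\ra\ge\mu\}$. Then $\IP(\tau_\mu\le T)\le m/\mu$, and
\begin{gather}
\IE\int_{t_0}^{T\wedge\tau_\mu}k\big(\sigma_m(w_t),\sigma_m(w_t)\big)\,dt\le Cm\mu,\label{qv}\\
\sup_{t_0\le t\le T}\IE\big[\|w_t\|_p^p;\ t<\tau_\mu\big]\le CmH^{p-1}.\label{lp}
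\end{gather}
\end{lemma}

\begin{proof}
The mass $\la w_t,1\ra$ is a nonnegative supermartingale that starts at $m$ and has drift $-\bar\nu\la w_t,1\ra$. This gives the first claim. It\^o's formula for its square, stopped at $\tau_\mu$, gives \eqref{qv}.

Let $U^p$ be the left side of \eqref{lp}. It is finite because $\sigma_m$ is Lipschitz. Let $U_*^p=mH^{p-1}$. Distinguishing $y\le H$ from $y>H$, we have
\[
y^{\gamma p}\le H^{(\gamma-1)p}(H^{p-1}y+y^p).
\]
Hence $\sigma_m(w_t)\one_{\{t<\tau_\mu\}}$ has norm at most $CH^{\gamma-1}(U_*+U)$ in $L^p(\Omega\times\TT)$.

Let $\vartheta\in(0,1)$ and write $w_t$ in mild form from the time $t'=t_0\vee(t-\vartheta\rho^\beta)$. On $\{t'<\tau_\mu\}$ the semigroup term is at most $C_\vartheta H$. For $t'=t_0$ this holds because $\varphi_z\le C\ell^\kappa$. Otherwise it follows from Lemma~\ref{heat}(a) and $\mu\rho^{-q}=H$. The expected mass of this term is at most $m$, so its norm in $L^p(\Omega\times\TT)$ is at most $C_\vartheta U_*$.

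Since $H^{2-2\gamma}=\rho^{\beta-\alpha}$, Lemma~\ref{conv}(a) now gives
\[
U\le C_\vartheta U_*+C\vartheta^{(1-\alpha/\beta)/2}(U_*+U).
\]
Choosing $\vartheta$ small proves \eqref{lp}.
\end{proof}

\begin{lemma}\label{survive}
For $0<t\le T$ we have $\IP(\zeta>t)\le Cm\,t^{\eps-a}$.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{height} with $\rho^\beta=t^{1+\eta}$, so that $\mu=t^{a-\eps}$. If $\mu<m$ there is nothing to prove. So assume $\rho\ge\ell$, which implies $t\ge2t_0$ for large $n$.

Put $K=t^{-\eps}=\mu/t^a$. By \eqref{exps}, $KH\le y_1$. Splitting the values of $w$ at $m^2$ and at $KH$, and using \eqref{sigma}, we obtain
\[
A\le m^2+C(KH)^{1-\gamma}S+(KH)^{1-p}\|w\|_p^p .
\]
On $\{\zeta>t\}$ we have $A\ge ct^a$ throughout $[t/2,t]$, by \eqref{AY}. Also $m^2=o(t_0^a)$, because $a<2a_0$. So on this event at least one of the inequalities
\[
\int_{t/2}^tS^2\,dt'\ge ct^{1+2a}(KH)^{2\gamma-2},\qquad
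\int_{t/2}^t\|w\|_p^p\,dt'\ge ct^{1+a}(KH)^{p-1}
\]
holds.

On $[t/2,t]$, \eqref{klow} and $k\ge0$ give $S^2\le Cr(t)^\alpha k(\sigma_m(w),\sigma_m(w))$. Markov's inequality and Lemma~\ref{height} now yield
\begin{align*}
\IP(\zeta>t)&\le\frac m\mu+C\,\frac{m\mu\,r(t)^\alpha(KH)^{2-2\gamma}}{t^{1+2a}}+\frac{Cm}{t^aK^{p-1}}\\
&\le C\,\frac m\mu\Big(1+\frac{K^4r(t)^\alpha\rho^{\beta-\alpha}}{t}\Big).
\end{align*}
The last fraction is a power of $t$ with exponent
\[
-4\eps-\eps\alpha/\beta+\eta(1-\alpha/\beta)=\eps(1-\alpha/\beta)>0 .\qedhere
\]
\end{proof}

\begin{proof}[Proof of the lower bound in Proposition \ref{events}(b)]
Outside $E_z$ we have $Y_\zeta=\zeta^a$. By Lemma~\ref{survive},
\[
m-T^a\IP(E_z)\le\IE\zeta^a\le\sum_{j\ge0}(2^{-j}T)^a\,\IP(\zeta>2^{-j-1}T)\le CmT^\eps\le m/2 .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{events}(c)]
Let $z'=(s',x')$ with $s\le s'$, and mark the objects belonging to $w^{z'}$ with a prime. Here $Y$ and $Y'$ are indexed by the original time. Put $\varrho=|x-x'|$ and
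\[
t_1=\varrho^{\beta(1+\eps)/(1-\eps)},\qquad t_2=t_1\vee(s'-s+t_0).
\]
Let $t^*\ge s'$ be the time at which the clock of $w^z$ shows $t_2$.

On $E_z$ we have $Y_{t^*}\ge(t_2\wedge T)^a$. The conditional probability of $E_{z'}$ given the past at $t^*$ is at most $Y'_{t^*}T^{-a}$. Therefore
\[
\IP(E_z\cap E_{z'})\le T^{-a}(t_2\wedge T)^{-a}\,\IE[Y_{t^*}Y'_{t^*}].
\]
Since $d(z,z')\le CT$, we have $(t_2\wedge T)^a\ge c\,d(z,z')^{a'}$. It remains to prove that
\begin{equation}\label{prod}
\IE[Y_{t^*}Y'_{t^*}]\le4m^2 .
\end{equation}

If $t^*=s'$, the left side equals $m^2$. Otherwise both clocks are at most $t_1$ during $[s',t^*]$. The radii $r,r'$ of the two balls then satisfy
\[
r,r'\le\varrho^{1+\eps}\le\varrho/4 .
\]
Let $Q$, $Q'$ and $\tilde Q$ be the time derivatives of $\la Y\ra$, $\la Y'\ra$ and $\la Y,Y'\ra$. As long as neither process is stopped, \eqref{klow} and \eqref{kup} give
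\[
0\le\tilde Q\le C\varrho^{-\alpha}\frac{YS}{A}\,\frac{Y'S'}{A'}\le C\Big(\frac r\varrho\Big)^{\alpha/2}\Big(\frac{r'}\varrho\Big)^{\alpha/2}\sqrt{QQ'} .
\]
We have $r/\varrho\le r^{\eps/(1+\eps)}$. By the definition of $\zeta$ we also have $r\le Y^{(1-\eps)/(\beta a)}$. The same bounds hold with primes. Thus
\begin{equation}\label{corr}
0\le\tilde Q\le C(YY')^\delta\sqrt{QQ'},\qquad \delta=\frac{\alpha\eps(1-\eps)}{2\beta a(1+\eps)}\in(0,1).
\end{equation}
Once one of the processes is stopped, $\tilde Q=0$ and \eqref{corr} is trivial.

Let $f(y)=y-y^{1+\delta}$. On $(0,T^a]$ we have $y/2\le f(y)\le y$, $0\le f'\le1$ and $f''(y)\le-\delta y^{\delta-1}$. The drift of $f(Y)f(Y')$ is therefore at most
\[
-\frac\delta4\big(Y^{\delta-1}Y'Q+(Y')^{\delta-1}YQ'\big)+\tilde Q
\le\Big(-\frac\delta2(YY')^{\delta/2}+C(YY')^\delta\Big)\sqrt{QQ'} .
\]
This is nonpositive for small $T$, because $Y,Y'\le T^a$. So $f(Y)f(Y')$ is a bounded supermartingale on $[s',t^*]$, and
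\[
\IE[Y_{t^*}Y'_{t^*}]\le4\,\IE[f(Y_{s'})]\,f(m)\le4m^2 .\qedhere
\]
\end{proof}

\section{Proof of Proposition \ref{comp}}\label{sec6}

Fix $K$. After multiplying $u$ by the indicator of $\{\tau_K>s_0\}$ and stopping at $\tau_K$, we may assume that the bounds in the proposition hold. In this section constants may depend on $K$.

Let $h\in(0,1)$ and $M\ge1$, and put
\[
\cA=h-h^2L,\qquad G=\cA^{-1}=h^{-2}\int_0^\infty e^{-t/h}P_t\,dt .
\]
We write $G$ also for the kernel of this operator, which is nonnegative. By Lemma~\ref{heat}(a), for all $\delta>0$,
\begin{equation}\label{green}
\sup_{x,x'}\int(G*p_\delta)(x-y)k(x',y)\,dy\le Ch^{-1-\alpha/\beta}=Ch^{-2\gamma_c}.
\end{equation}

Choose a smooth function $\Gamma$ with $\Gamma=0$ on $[0,1]$, $0\le\Gamma'\le M$, and $\Gamma'=M$ outside $[-h/M,1+h/M]$. Let $\hat\Gamma(y)=\int_0^y\Gamma\ge0$. For $v\in C(\TT)$ define
\[
F(v)=\max_f\Big\{\la v,f\ra-\tfrac12\la f,\cA f\ra-\la\hat\Gamma(f),1\ra\Big\}\ge0,
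\]
where $f$ ranges over the form domain of $\cA$. The maximizer solves
\begin{equation}\label{EL}
\cA f+\Gamma(f)=v .
\end{equation}
This is the fixed point equation $f=(\cA+M)^{-1}(v+Mf-\Gamma(f))$, whose right side is a contraction on $C(\TT)$ with constant $M/(M+h)$. By the implicit function theorem, $f$ depends smoothly on $v\in C(\TT)$, with bounded derivatives. So $F$ is smooth, and
\[
DF(v)=f,\qquad D^2F(v)(e,e)=\la e,(\cA+\Gamma'(f))^{-1}e\ra .
\]

\begin{lemma}\label{Flem}
Let $\|v\|_\infty\le K$ and $O=\{x:-h/M\le f(x)\le1+h/M\}$. Then
\begin{enumerate}
\item[(a)] $-(K+1)/M\le f\le1+(K+1)/M$;
\item[(b)] $\la Lv,f\ra\le-\int_O(|v|/h-3)_+^2\,dx$ if $v$ is smooth;
\item[(c)] $D^2F(v)(e,e)\le\la\one_Oe,G(\one_Oe)\ra+\|e\|_2^2/M$.
\end{enumerate}
\end{lemma}

\begin{proof}
At a positive maximum of $f$ we have $\cA f\ge0$, so $\Gamma(f)\le K$ there by \eqref{EL}. Together with the analogous bound at a negative minimum, this gives (a).

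Since $P_t$ is symmetric and $\Gamma$ is nondecreasing, $\la\Gamma(f),(P_t-1)f\ra\le0$. Hence $\la\Gamma(f),Lf\ra\le0$, and \eqref{EL} gives
\[
\la v,Lf\ra=h\la f,Lf\ra-h^2\|Lf\|_2^2+\la\Gamma(f),Lf\ra\le-h^2\|Lf\|_2^2 .
\]
On $O$ we have $|f|\le2$ and $|\Gamma(f)|\le h$, so $|v|\le h^2|Lf|+3h$ there. This proves (b).

For (c), write
\[
D^2F(v)(e,e)=\sup_\phi\big\{2\la e,\phi\ra-\la\phi,\cA\phi\ra-\la\Gamma'(f),\phi^2\ra\big\},
\]
and split $e=\one_Oe+\one_{O^c}e$. Maximize the first part against $\la\phi,\cA\phi\ra$ and the second against $M\int_{O^c}\phi^2$.
\end{proof}

For $\delta>0$, the process $v_t=P_\delta u_t$ is a semimartingale in every Sobolev space on $\TT$. We apply It\^o's formula \cite[Section 4.4]{DZ14} to $F(v_t)$ and estimate its terms.

The covariance of the noise in $v$ is
\[
C_\delta(x,y)=\iint p_\delta(x-x')p_\delta(y-y')D(x')D(y')k(x',y')\,dx'dy' .
\]
We use Lemma~\ref{Flem}(c), the bound $2|D(x')D(y')|\le D(x')^2+D(y')^2$, symmetry and \eqref{green}. They show that the second order term is at most
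\[
\iint_{O\times O}G(x-y)|C_\delta(x,y)|\,dx\,dy+\frac{C(\delta)}M
\le C\int_OP_\delta\big[(|u|/h)^{2\gamma_c}\big]dx+\frac{C(\delta)}M .
\]
The term coming from $L$ is bounded by Lemma~\ref{Flem}(b).

For the term coming from $g$, note that $\la v,f\ra\ge F(v)\ge0$. Lemma~\ref{Flem}(a) then gives
\[
\la|v|,f\ra=2\la v^+,f\ra-\la v,f\ra\le2\la v^+,1\ra+C/M .
\]
Since $g\le K|u|$, it follows that
\[
\la P_\delta g,f\ra\le2K\la v^+,1\ra+C\big\|P_\delta|u|-|v|\big\|_1+C/M .
\]

Finally we compare $F$ with $\int v^+$. Since $v_{s_0}\le0$, Lemma~\ref{Flem}(a) gives $F(v_{s_0})\le C/M$. For all $v$,
\[
F(v)\ge F_h(v):=\sup\big\{\la v,\phi\ra-\tfrac12\la\phi,\cA\phi\ra:\ \phi\in C^\infty(\TT),\ 0\le\phi\le1\big\}.
\]
The functional $F_h$ is nonnegative, is Lipschitz on $L^1(\TT)$, and increases to $\la v^+,1\ra$ as $h\downarrow0$.

Take expectations, and bound the sum of the two integrals over $O$ by the integral over $\TT$ of the positive part of the integrand. Let $M\to\infty$ and then $\delta\to0$. By bounded convergence,
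\[
\IE F_h(u_{t\wedge\tau_K})\le\IE\int_{s_0}^{t\wedge\tau_K}\Big(2K\la u_s^+,1\ra+\int\Theta(|u_s|/h)\,dx\Big)ds,
\]
where
\[
\Theta(y)=\big[Cy^{2\gamma_c}-(y-3)_+^2\big]_+ .
\]
Because $0<2\gamma_c<2$, the function $\Theta$ is bounded and vanishes at $0$ and for large $y$. Thus $\Theta(|u_s(x)|/h)\to0$ at every point as $h\to0$. Dominated convergence gives
\[
\IE\la u_{t\wedge\tau_K}^+,1\ra\le2K\int_{s_0}^t\IE\la u_{s\wedge\tau_K}^+,1\ra\,ds .
\]
By Gronwall's lemma, $u\le0$ up to $\tau_K$. Letting $K\to\infty$ completes the proof. \qed

\appendix
\section{Appendix}

\begin{proof}[Proof of Lemma \ref{heat}]
We have
\[
p_t(x)=\sum_{j\in\ZZ^q}e^{-t\Psi(2\pi j)}e^{2\pi ij\cdot x}.
\]
With \eqref{symbol}, this gives smoothness and the first bound in (a). It also gives $\|\nabla p_t\|_\infty+\|\partial_tp_t\|_\infty\le Ct^{-C}$ on bounded time intervals. For the second bound in (a), use \eqref{kernel} and split the integral at $|x'-y|=t^{1/\beta}\wedge1$. For white noise the second bound coincides with the first.

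For (b), the Fourier coefficients of $\phi_0(\cdot/r)$ are $r^q\hat\phi_0(2\pi rj)$. Now use the rapid decay of $\hat\phi_0$ and $\Psi(\xi)\le C(1+|\xi|^\beta)$.

In the sum in (c) only the frequencies in $n\ZZ^q$ survive. So the sum is at most $n^q\sum_je^{-t\Psi(2\pi nj)}\le n^q\sum_je^{-c|j|^\beta}$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{conv}]
We treat colored noise; for white noise replace $|y-y'|^{-\alpha}$ by $\delta(y-y')$. Burkholder's inequality, \eqref{kernel} and Minkowski's inequality in $L^{p/2}(\Omega\times\TT)$ give
\[
\|I_t\|^2_{L^p(\Omega\times\TT)}\le C_p\int_s^t\|D_r\|_{L^p(\Omega\times\TT)}^2\iint\frac{p_{t-r}(y)p_{t-r}(y')}{|y-y'|^{\alpha}}\,dy\,dy'\,dr .
\]
Part (a) follows from Lemma~\ref{heat}(a).

The same estimate holds with the norm $\sup_x\|\cdot\|_{L^p(\Omega)}$. Under the hypothesis of (b), localization and Gronwall's lemma then bound all pointwise moments of $I$ and $D$.

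For the increments, let $\Delta=p_r(x-\cdot)-p_{r+t'-t}(x'-\cdot)$ with $t\le t'$, and put $\delta_0=|t-t'|+|x-x'|$. Lemma~\ref{heat}(a) gives
\[
k(|\Delta|,|\Delta|)\le C\|\Delta\|_1(1+r^{-\alpha/\beta}).
\]
Since $\TT$ has volume one, $\|\Delta\|_1\le2\wedge(C\delta_0r^{-C})\le C\delta_0^cr^{-Cc}$ for every $c\in(0,1)$. For small $c$ the resulting bound is integrable at $r=0$. The stochastic integral over $[t,t']$ is estimated as in (a). Hence
\[
\|I_t(x)-I_{t'}(x')\|_{L^p(\Omega)}\le C_p\,\delta_0^{c'}
\]
for some $c'>0$ that does not depend on $p$. Kolmogorov's criterion gives the H\"older bound. The last assertion follows from $I_0=0$ and Markov's inequality with a high moment.
\end{proof}

\end{document}
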